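\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\erfc}{erfc}

\title[Gaussian fillings and entropy lower bounds]{Gaussian fillings and entropy lower bounds in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed surface in Euclidean space, of any topological type and any codimension, has entropy greater than $10/7$. This is more than $97\%$ of the entropy of the round sphere, which Colding and Minicozzi conjectured to be the minimum. In dimensions three and four the entropy is greater than $4/3$. Both bounds come from a sharp inequality, valid in every dimension and codimension, for the Gaussian volume needed to fill a shrinker.
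\end{abstract}

\maketitle

\section{Introduction}

A closed submanifold moving by mean curvature flow (MCF) disappears in finite time. The simplest way to disappear is in a round point, and one expects that no other way takes less entropy. This is known for hypersurfaces, where it rests on the classification of generic singularities in \cite{CM1}.

No such classification is available in higher codimension. Colding and Minicozzi, \cite{CM3}, bounded the entropy of closed generic singularities of surfaces from above in terms of the genus, once the codimension is large. We give a bound from below. It holds for all closed surfaces, does not depend on the genus or the codimension, and is within $3\%$ of optimal.

The Gaussian area and the entropy, \cite{CM1}, of a submanifold $M^n \subset \RR^N$ are
\begin{align}
 F(M) = (4\pi)^{-\frac n2} \int_M \e^{-\frac{|x|^2}{4}} \quad\text{and}\quad \lambda(M) = \sup_{c>0,\, x_0} F(c\,M + x_0) \, .
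\end{align}
A plane has entropy one. The entropies of the round spheres decrease to $\sqrt 2$, with
\begin{align}
 \lambda(\Sph^2) = \frac{4}{\e} = 1.471\ldots , \quad \lambda(\Sph^3) = 1.453\ldots , \quad \lambda(\Sph^4) = 1.443\ldots \, .
\end{align}
Colding and Minicozzi conjectured in \cite{CM2} that $\lambda(M) \geq \lambda(\Sph^n)$ for closed $M^n$ in every codimension.

\begin{Thm} \label{t:main}
Let $M^n \subset \RR^N$ be a closed immersed submanifold, orientable or not, with $N$ arbitrary. Then
\begin{align}
 \lambda(M) &> \frac{10}{7} = 1.428\ldots \quad \text{if } n = 2 \, , \label{e:main2} \\
 \lambda(M) &> \frac43 \quad \text{if } n = 3 \text{ or } 4 \, . \label{e:main4}
\end{align}
\end{Thm}

This does not settle the conjecture. It gives $\lambda(M) > 0.97\,\lambda(\Sph^2)$ for surfaces and $\lambda(M) > 0.91\,\lambda(\Sph^n)$ for $n=3,4$. The end of the paper explains where the rest is lost.

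In codimension one, the sharp bound is due to Colding-Ilmanen-Minicozzi-White, \cite{CIMW}, for closed shrinkers, and to Bernstein-Wang, \cite{BW}, and Zhu, \cite{Z}, for all closed hypersurfaces; see also \cite{KZ}. In higher codimension, the closest results concern surfaces of special topological type. S. Wang, \cite{Wa}, proved the sharp bound for shrinkers that are diffeomorphic to $\Sph^2$. Bernstein, \cite{B}, showed that shrinking projective planes have more entropy than the round sphere. Bernstein-Ketover, \cite{BK}, used minimal fillings to get the bound $\frac32$ for surfaces that do not smoothly bound. Without a topological assumption, the earlier bounds that we know of are of the form $1+\epsilon$ and come from local regularity, \cite{W2}.

\vskip1mm
Singularities of MCF are modeled on {\emph{shrinkers}}, that is, solutions of $\bH = \frac12\, x^{\perp}$. Instead of classifying these, we will measure how hard they are to fill. The {\emph{Gaussian filling volume}} of $\Sigma^n$ is
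\begin{align}
 \Fill(\Sigma) = \inf \left\{ F(Q) \, : \, \partial Q = \Sigma \bmod 2 \right\} \, ,
\end{align}
where $Q$ is a locally rectifiable $(n+1)$-chain mod $2$ and $F(Q)$ is its $(n+1)$-dimensional Gaussian area. For $h \geq 0$, set
\begin{align} \label{e:beta}
 \beta_n(h) = \frac{1}{\sqrt{4\pi}} \int_0^{\infty} \left( 1 + \frac{h\,t}{n} \right)^n \e^{-h\,t - \frac{t^2}{4}} \, dt \, .
\end{align}
This function is decreasing and $\beta_n(0) = \frac12$. In the next theorem, $\Sigma$ may be singular and non-compact; {\emph{cyclic}} means that it has no boundary mod $2$.

\begin{Thm} \label{t:fill}
If $\Sigma^n \subset \RR^N$ is a cyclic shrinker, then
\begin{align} \label{e:fill}
 \Fill(\Sigma) + (4\pi)^{-\frac n2} \int_{\Sigma} \beta_n(|\bH|) \, \e^{-\frac{|x|^2}{4}} \geq 1 \, .
\end{align}
In particular, $\Fill(\Sigma) \geq 1 - \frac12\, \lambda(\Sigma)$. Equality holds in \eqref{e:fill} for the round sphere $\Sph^n_{\sqrt{2n}}$ and for planes of multiplicity one and two.
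\end{Thm}

Thus a shrinker with little entropy is hard to fill. On the other hand, a shrinker that disappears is filled by the track of its own flow, and we will bound the Gaussian volume of this track in terms of the entropy. Theorem \ref{t:main} follows by playing the two bounds against each other.

To prove Theorem \ref{t:fill}, we project $\RR^N$ to the nearest point of a minimal filling. The interior of the filling receives at most its own Gaussian area, and a boundary point receives at most half of its normal space. The Jacobian estimate for the normal map goes back to Heintze-Karcher, \cite{HK}, and Almgren, \cite{Am}. Brendle, \cite{Br}, integrated it against a Gaussian to remove the dependence on the codimension, and Santilli, \cite{Sa}, developed it for varifolds. The reduction to a shrinker that disappears follows \cite{BW}.

Throughout, $1 \leq n < N$ and $f = \frac{|x|^2}{4}$. As in \cite{CM3}, the sign of $\bH$ is chosen so that it points out of a round sphere.

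\section{Shrinkers}

Let $\Gamma$ be an integral $m$-varifold. Integrals over $\Gamma$ are taken with multiplicity, and $\mu_{\Gamma}$ is the area measure of $\Gamma$ times $(4\pi)^{-\frac m2}\, \e^{-f}$. We say that $\Gamma$ is {\emph{$F$-stationary}} in an open set $U$ if
\begin{align} \label{e:stat}
 \int \left( \dv_{\Gamma} X - \frac12 \, \langle x , X \rangle \right) d\mu_{\Gamma} = 0
\end{align}
for every $C^1$ vector field $X$ with compact support in $U$. Equivalently, its generalized mean curvature in $U$ is $\bH = \frac12\, x^{\perp}$. Since $\bH$ is locally bounded, the density is at least one at every point of $U \cap \spt \Gamma$. Hence this set is countably rectifiable and $\cH^m$-almost every point of it has a tangent plane and a positive integer density. Near a point of density one, $\Gamma$ is a smooth submanifold with multiplicity one, \cite{Al}.

From now on, a {\emph{shrinker}} is a nonzero integral $n$-varifold $\Sigma$ that has finite entropy and is $F$-stationary in $\RR^N$. Its area in any ball of radius $r$ is at most $C_n\, \lambda(\Sigma)\, r^n$. The points of odd multiplicity define a chain $[\Sigma]$ mod $2$, see \cite{W3}, and a filling of $\Sigma$ is a chain with boundary $[\Sigma]$. We say that $\Sigma$ is
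\begin{itemize}
\item {\emph{cyclic}} if $\partial [\Sigma] = 0$,
\item {\emph{collapsed}} if $F(\rho\, \Sigma) \to 0$ as $\rho \to 0$ (cf. \cite{BW}).
\end{itemize}
Closed immersed shrinkers have both properties. Taking the product with a Euclidean factor preserves both properties and does not change $F$.

The following function records the effect of integrating along the flow of a shrinker:
\begin{align} \label{e:alpha}
 \alpha(t) = \alpha_n(t) = \int_0^1 s^{\frac{n-1}{2}} \, \e^{(1-s)\,t} \, ds \quad \text{for } t \geq 0 \, .
\end{align}
All of its derivatives are positive. By the Cauchy-Schwarz inequality, $\alpha'/\alpha$ and $\alpha''/\alpha'$ are nondecreasing.

\begin{Lem} \label{l:identity}
If $\Sigma^n$ is a shrinker, then
\begin{align} \label{e:identity}
 F(\Sigma) = \int \left( \frac12\, \alpha(f) + \alpha'(f)\, |\bH|^2 \right) d\mu_{\Sigma} \, .
\end{align}
\end{Lem}

\begin{proof}
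For $0 < s \leq 1$, set $\Theta(s) = F(\sqrt s\, \Sigma) = s^{\frac n2} \int \e^{(1-s) f} \, d\mu_{\Sigma}$. The area bounds allow $X = \e^{(1-s) f}\, x$ in \eqref{e:stat}. Since $|x^T|^2 = 4\,f - 4\,|\bH|^2$, this gives
\begin{align}
 \int \left( n - 2\,s\,f - 2\,(1-s)\,|\bH|^2 \right) \e^{(1-s) f} \, d\mu_{\Sigma} = 0 \, .
\end{align}
Therefore $s\, \Theta'(s) = (1-s)\, s^{\frac n2} \int |\bH|^2\, \e^{(1-s) f} \, d\mu_{\Sigma}$ and
\begin{align}
 \left( \sqrt s \; \Theta \right)' = s^{\frac{n-1}{2}} \int \left( \frac12 + (1-s)\, |\bH|^2 \right) \e^{(1-s) f} \, d\mu_{\Sigma} \, .
\end{align}
Integrate this over $(0,1)$. There is no boundary term at $0$ because $\Theta \leq \lambda(\Sigma)$.
\end{proof}

\subsection{Collapsed shrinkers}

A collapsed shrinker is filled by the cone that its flow sweeps out.

\begin{Lem} \label{l:cone}
If $\Sigma^n$ is a cyclic collapsed shrinker, then
\begin{align} \label{e:cone}
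 \Fill(\Sigma) \leq \frac{1}{\sqrt{4\pi}} \int \alpha(f)\, |\bH| \, d\mu_{\Sigma} < \infty \, .
\end{align}
\end{Lem}

\begin{proof}
We have $\alpha \leq C\, \alpha'$ and $2\,|\bH| \leq 1 + |\bH|^2$, so the integral is finite by Lemma \ref{l:identity}. Let $Q_{\epsilon}$ be the image of the chain $[\epsilon,1] \times [\Sigma]$ under the proper map $(\rho,x) \mapsto \rho\, x$. Since $\Sigma$ is cyclic, $\partial Q_{\epsilon} = [\Sigma] + [\epsilon\, \Sigma]$. The Jacobian of the map is $\rho^n\, |x^{\perp}| = 2\, \rho^n\, |\bH|$. Substituting $s = \rho^2$ gives
\begin{align}
 F(Q_{\epsilon}) \leq (4\pi)^{-\frac{n+1}{2}} \int_{\Sigma} \int_0^1 2\, \rho^n\, |\bH|\, \e^{-\rho^2 f} \, d\rho = \frac{1}{\sqrt{4\pi}} \int \alpha(f)\, |\bH| \, d\mu_{\Sigma} \, .
\end{align}
The same computation over $[\epsilon',\epsilon]$ shows that the $Q_{\epsilon}$ converge locally in mass as $\epsilon \to 0$. Since $\Sigma$ is collapsed, $[\epsilon\, \Sigma] \to 0$ locally in mass. The limit is therefore a filling of $\Sigma$.
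\end{proof}

The next proposition reduces Theorem \ref{t:main} to a statement about these shrinkers.

\begin{Pro} \label{p:reduce}
If $M^n \subset \RR^N$ is closed and $\lambda(M) < 2$, then there is a cyclic collapsed shrinker $\Sigma^n \subset \RR^N$ with $F(\Sigma) \leq \lambda(M)$.
\end{Pro}

Following White, \cite{W4}, an integral Brakke flow is {\emph{standard}} if almost every time slice has no boundary mod $2$ and the flow is smooth in a full space-time neighborhood of each point of Gaussian density one. We will use the following facts, which hold in any codimension.
\begin{enumerate}
\item Every closed embedded submanifold is the initial condition of a standard flow that is smooth for a short time. Weak limits of standard flows are standard. See \cite{I}, \cite{W2}, \cite{W3}, \cite{W4}.
\item Entropy does not increase along the flow or under blowup. At each point of the space-time support after the initial time there is a tangent flow. For $t<0$, it equals $\sqrt{-t}\; \Sigma$ for a shrinker $\Sigma$. See \cite{H}, \cite{W1}, \cite{CM1}.
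\item Suppose that a flow equals $\sqrt{-t}\; \Sigma$ for $t<0$ and $\Sigma$ is invariant under translation by a linear subspace $\cV$. Then, for $t<0$, any tangent flow at $(x,0)$ is invariant under $\cV + \RR\, x$. See \cite{W1}.
\end{enumerate}

\begin{proof}[Proof of Proposition \ref{p:reduce}]
A double point would force $\lambda(M) \geq 2$, so $M$ is embedded. The flow given by (1) stays in a shrinking ball. Its space-time support is thus compact and contains a point where the time is largest. A tangent flow at this point is standard, is empty for $t>0$, and equals $\sqrt{-t}\; \Sigma$ for $t<0$, where $\Sigma$ is a shrinker with $\lambda(\Sigma) \leq \lambda(M)$. Among all flows with these three properties, choose one where $\Sigma$ is invariant under a subspace $\cV$ of the largest possible dimension. Since the flow is standard, $\Sigma$ is cyclic.

Suppose that $\dim \cV = n$. Then $\Sigma$ is a union of planes parallel to $\cV$ with $x^{\perp} = 0$. Since $\lambda(\Sigma) < 2$, it is $\cV$ with multiplicity one. The flow is then smooth near the space-time origin, which is impossible because it is empty for $t>0$. Hence $\dim \cV \leq n-1$.

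No point $(x,0)$ with $x \notin \cV$ lies in the support of the flow, since by (1)--(3) a tangent flow there would contradict the choice of $\cV$. Given $0 < \delta < 1 < R$, it follows that $B_R \cap \spt(\rho\, \Sigma)$ lies within $\delta$ of $\cV$ for all small $\rho$. Covering this set by $C\, (R/\delta)^{n-1}$ balls of radius $2\,\delta$ shows that the area of $\rho\, \Sigma$ in $B_R$ is at most $C\, R^{n-1}\, \delta$. By the area bounds, the Gaussian area outside $B_R$ goes to zero as $R \to \infty$, uniformly in $\rho$. Thus $\Sigma$ is collapsed.
\end{proof}

\section{The Hessian inequality}

In this section, $S \subset \RR^N$ is a nonempty closed set and $\Gamma$ is an integral $m$-varifold, $m<N$, that is $F$-stationary in an open set $U$. We assume that $Z = U \cap \spt \Gamma$ is contained in $S$. We will bound the Gaussian measure of the set of points whose nearest point in $S$ lies in $Z$.

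The nearest points to $y$ are the points that achieve the supremum in
\begin{align}
 u(y) = \sup_{z \in S} \left( \langle z , y \rangle - \frac{|z|^2}{2} \right) \, .
\end{align}
The function $u$ is convex. Wherever it is differentiable, the nearest point is unique and is given by $\xi(y) = \nabla u(y)$. For $x \in S$, set
\begin{align} \label{e:Nx}
 \cN_x = \left\{ v \in \RR^N \, : \, \langle v , z - x \rangle \leq \frac12\, |z-x|^2 \text{ for all } z \in S \right\} \, .
\end{align}
Thus $v \in \cN_x$ exactly when $x$ is a nearest point to $x+v$. If $\Gamma$ has a tangent plane at $x \in Z$, then \eqref{e:Nx} forces $\cN_x$ to lie in the normal space.

Let $\mu$ and $\mu_x^{\perp}$ be the probability measures on $\RR^N$ and on this normal space with densities proportional to $\e^{-|v|^2/4}$. Define
\begin{align}
 k_m(a) = \left( 1 + \frac am \right)_+^m \, \e^{-a} \, ,
\end{align}
and note that $0 \leq k_m \leq 1$.

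\begin{Pro} \label{p:HK}
(cf. \cite{HK}, \cite{Am}, \cite{Br}, \cite{Sa}) With $S$, $\Gamma$ and $Z$ as above,
\begin{align} \label{e:HK}
 \mu \left( \xi^{-1}(Z) \right) \leq (4\pi)^{-\frac m2} \int_Z \left( \int_{\cN_x} k_m(\langle \bH , v \rangle) \, d\mu_x^{\perp}(v) \right) \e^{-f(x)} \, d\cH^m(x) \, .
\end{align}
\end{Pro}

No regularity of $\Gamma$ is needed. The next lemma replaces the usual formula for the Jacobian of the normal map.

\begin{Lem} \label{l:hess}
Suppose that $u$ has a second order Taylor expansion at $y$, with Hessian $B$, and that $x = \xi(y) \in Z$. If $b_1 \geq \dots \geq b_N \geq 0$ are the eigenvalues of $B$, then $b_m > 0$ and
\begin{align} \label{e:hess}
 \sum_{i=1}^m \frac{1}{b_i} \leq m + \frac12\, \langle x , y - x \rangle \, .
\end{align}
\end{Lem}

\begin{proof}
Set $v = y - x$ and, for $\epsilon > 0$, set $P = (B + \epsilon\, I)^{-1}$. If $z = x + d \in S$ and $w \in \RR^N$, then $\langle z , y + w \rangle - \frac12\, |z|^2 \leq u(y+w)$. Expanding both sides gives
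\begin{align}
 \langle d , v \rangle - \frac12\, |d|^2 + \langle d , w \rangle - \frac12\, \langle B\, w , w \rangle \leq o(|w|^2) \, .
\end{align}
Take $w = P\, d$. The last two terms on the left add up to $\frac12\, \langle P\, d , d \rangle + \frac{\epsilon}{2}\, |w|^2$. It follows that
\begin{align}
 \phi(z) = \langle z - x , v \rangle + \frac12\, \langle (P - I)(z-x) , z - x \rangle
\end{align}
is negative at all points $z \ne x$ of $S$ near $x$, while $\phi(x) = 0$.

Let $\tau$ be the sum of the $m$ smallest eigenvalues of $\Hess \phi = P - I$. We claim that $\tau \leq \frac12\, \langle x , v \rangle$. If not, choose a ball $B_{2r}(x) \subset U$ on which $\tau > \frac12\, \langle z , \nabla \phi(z) \rangle$ and on which $\phi < 0$ at all points of $S \setminus \{x\}$. Choose $\delta > 0$ so that $\phi < -\delta$ at the points of $S$ with $\frac r2 \leq |z-x| \leq r$. Let $X$ be $(\phi + \delta)_+^2\, \nabla \phi$ times a cutoff function that is one on $B_{r/2}(x)$ and is supported in $B_r(x)$. The cutoff is one near every point of $\spt \Gamma \cap B_r(x)$ where $\phi \geq -\delta$, so \eqref{e:stat} gives
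\begin{align}
 0 = \int_{B_r(x)} \left\{ 2\, (\phi+\delta)_+ \, |\nabla^T \phi|^2 + (\phi+\delta)_+^2 \left( \Tr_{\Gamma} \Hess \phi - \frac12\, \langle z , \nabla \phi \rangle \right) \right\} d\mu_{\Gamma}(z) \, .
\end{align}
Since $\Tr_{\Gamma} \Hess \phi \geq \tau$, the integrand is nonnegative and is positive near $x$. This contradicts $x \in \spt \Gamma$ and proves the claim.

The claim says that $\sum_{i \leq m} (b_i + \epsilon)^{-1} \leq m + \frac12\, \langle x , v \rangle$. Let $\epsilon \to 0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:HK}]
By Alexandrov's theorem, at almost every $y$ the function $u$ has a second order expansion and $\xi$ is differentiable, relative to its domain, with derivative $B$. Let $E$ be the set of these $y$ with $\xi(y) \in Z$. The $m$-dimensional Jacobian of $\xi$ is $J = \| \Lambda^m B \| = b_1 \cdots b_m$. Lemma \ref{l:hess} and the arithmetic-geometric mean inequality give on $E$ that
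\begin{align} \label{e:amgm}
 1 \leq J(y) \left( 1 + \frac{\langle \xi(y) , y - \xi(y) \rangle}{2\,m} \right)_+^m \, .
\end{align}
The set $E$ is a countable disjoint union of measurable sets on which $\xi$ is Lipschitz, by 3.1.8 in \cite{Fe}. We can therefore integrate \eqref{e:amgm} using the coarea formula for maps into a rectifiable set, 3.2.22 in \cite{Fe}. Since $\xi^{-1}(x) \subset x + \cN_x$, we get
\begin{align}
 \mu(E) \leq (4\pi)^{-\frac N2} \int_Z \int_{\cN_x} \left( 1 + \frac{\langle x , v \rangle}{2\,m} \right)_+^m \e^{-\frac{|x+v|^2}{4}} \, d\cH^{N-m}(v) \, d\cH^m(x) \, .
\end{align}
For almost every $x$, each $v \in \cN_x$ is normal, so $\frac12\, \langle x , v \rangle = \langle \bH , v \rangle$. Expanding $|x+v|^2$ gives \eqref{e:HK}.
\end{proof}

\section{Sharp bounds for the Gaussian filling volume}

We will apply Proposition \ref{p:HK} twice: once to a shrinker and once to its filling. The first lemma shows that the filling blocks half of the normal directions to the shrinker.

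\begin{Lem} \label{l:half}
Let $Q$ be a filling of a shrinker $\Sigma$ and set $S = \spt \Sigma \cup \spt Q$. If $\Sigma$ has density one at $x$, then there is a unit normal $\eta$ at $x$ with $\langle v , \eta \rangle \leq 0$ for all $v \in \cN_x$.
\end{Lem}

\begin{proof}
In some ball $B_{3r_0}(x)$, the shrinker is a multiplicity one graph with small gradient over its tangent plane $T$. For small $p \in T$, the affine space $x + p + T^{\perp}$ meets this graph transversally in a single point $z_p$. For almost every such $p$, the slice of $Q$ by this space is a $1$-chain mod $2$, supported in $\spt Q$, whose boundary in $B_{3r_0}(x)$ is $z_p$.

Fix $r < r_0$. The support of the slice must meet $\partial B_r(z_p)$. Otherwise, its restriction to $B_r(z_p)$ would be a compactly supported $1$-chain with exactly one boundary point, while the number of boundary points is always even. Letting $p \to 0$ gives a unit vector $\eta_r \in T^{\perp}$ with $x + r\, \eta_r \in \spt Q$. By \eqref{e:Nx}, every $v \in \cN_x$ satisfies $\langle v , \eta_r \rangle \leq \frac r2$. Take $\eta$ to be a subsequential limit of $\eta_r$ as $r \to 0$.
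\end{proof}

The second lemma shows that the outward half contributes the most.

\begin{Lem} \label{l:worst}
If $\Omega$ is a half-space through the origin in the normal space to $\Sigma^n$ at $x$, then
\begin{align}
 \int_{\Omega} k_n(\langle \bH , v \rangle) \, d\mu_x^{\perp}(v) \leq \beta_n(|\bH|) \, .
\end{align}
\end{Lem}

\begin{proof}
Since $\log \frac{1+s}{1-s} \geq 2\,s$ for $0 \leq s < 1$, we have $k_n(-a) \leq k_n(a)$ for all $a \geq 0$. The integrand is thus at most the even function $k_n(|\langle \bH , v \rangle|)$. An even function has the same integral over every half-space through the origin. Over the half-space in the direction of $\bH$, this integral is \eqref{e:beta}. When $\bH = 0$, both sides are $\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:fill}]
Enlarging the ambient space cannot increase $\Fill(\Sigma)$, so we can assume that $N \geq n+2$. We can also assume that $\Fill(\Sigma)$ is finite. A minimizing sequence of fillings has locally bounded mass and a fixed boundary. The compactness and rectifiability theorems for chains mod $2$, \cite{Fl}, and lower semicontinuity give a filling $Q$ with $F(Q) = \Fill(\Sigma)$. Deformations supported in $U = \RR^N \setminus \spt \Sigma$ preserve the boundary, so $Q$ is $F$-stationary in $U$.

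Set $S = \spt \Sigma \cup \spt Q$. Since $k_{n+1} \leq 1$, Proposition \ref{p:HK} with $\Gamma = Q$ gives
\begin{align} \label{e:interior}
 \mu \left( \xi^{-1}(U \cap \spt Q) \right) \leq F(Q) \, .
\end{align}
Next, apply the proposition with $\Gamma = \Sigma$ in all of $\RR^N$ and the same $S$. Where $\Sigma$ has density one, the inner integral in \eqref{e:HK} is at most $\beta_n(|\bH|)$ by Lemmas \ref{l:half} and \ref{l:worst}. At almost every other point, the density is at least two and the inner integral is at most $2\, \beta_n(|\bH|)$ by Lemma \ref{l:worst}. Therefore
\begin{align} \label{e:boundary}
 \mu \left( \xi^{-1}(\spt \Sigma) \right) \leq \int \beta_n(|\bH|) \, d\mu_{\Sigma} \, .
\end{align}
The left sides of \eqref{e:interior} and \eqref{e:boundary} add up to one, which gives \eqref{e:fill}. The second claim follows since $\beta_n \leq \frac12$.

For the round sphere, the second term in \eqref{e:fill} is the Gaussian measure of the exterior of the ball in $\RR^{n+1}$, and the ball is a filling. A plane of multiplicity one is filled by a half-plane of one higher dimension, and a plane of multiplicity two by the zero chain. In each case the sum is one.
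\end{proof}

Combining Theorem \ref{t:fill} and Lemma \ref{l:cone} eliminates the filling.

\begin{Cor} \label{c:key}
If $\Sigma^n \subset \RR^N$ is a cyclic collapsed shrinker, then
\begin{align} \label{e:key}
 1 \leq \int \left( \beta_n(|\bH|) + \frac{\alpha(f)\, |\bH|}{\sqrt{4\pi}} \right) d\mu_{\Sigma} \, .
\end{align}
Equality holds for the round sphere.
\end{Cor}

\section{Proof of Theorem \ref{t:main}}

The integrand in \eqref{e:key} is unbounded. We will see that it becomes bounded, with a good constant, after subtracting a multiple of the integrand in \eqref{e:identity}.

\begin{Pro} \label{p:point}
Let $(n,p,c)$ be either $(2,\, 0.24,\, 0.7)$ or $(4,\, 0.26,\, 0.75)$. If $h \geq 0$ and $t \geq h^2$, then
\begin{align} \label{e:point}
 \beta_n(h) + \frac{\alpha(t)\, h}{\sqrt{4\pi}} + p \left( 1 - \frac12\, \alpha(t) - \alpha'(t)\, h^2 \right) < c \, .
\end{align}
\end{Pro}

The next two lemmas give linear bounds that reduce this to the positivity of six quadratic polynomials.

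\begin{Lem} \label{l:beta}
We have
\begin{align}
 \beta_2(h) &\leq 0.53 - 0.14\, h \ \text{ for } 0 \leq h \leq 1 \, , & \beta_2(h) &\leq 0.39 \ \text{ for } h \geq 1 \, , \\
 \beta_4(h) &\leq 0.534 - 0.1\, h \ \text{ for } 0 \leq h \leq \tfrac32 \, , & \beta_4(h) &\leq 0.38 \ \text{ for } h \geq \tfrac32 \, .
\end{align}
\end{Lem}

\begin{proof}
For $a \geq 0$, the function $k_n$ is decreasing and
\begin{align}
 k_n''(a) = \frac1n \left( \frac{a^2}{n} - 1 \right) \left( 1 + \frac an \right)^{n-2} \e^{-a} \geq -\frac1n \, .
\end{align}
Since $\int_0^{\infty} t^2\, \e^{-t^2/4} \, dt = \sqrt{4\pi}$, it follows that $\beta_n$ is decreasing and $\beta_n'' \geq -\frac1n$. On an interval of length $\delta$, the sum of $\beta_n$ and a linear function thus exceeds the larger of its endpoint values by at most $\frac{\delta^2}{8\,n}$.

The integrals $I_j = \int_0^{\infty} t^j\, \e^{-h\,t - t^2/4} \, dt$ satisfy
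\begin{align}
 I_0 = \sqrt{\pi}\; \e^{h^2} \erfc(h) \, , \quad I_1 = 2 - 2\,h\, I_0 \, , \quad I_{j+1} = 2\,j\, I_{j-1} - 2\,h\, I_j \, ,
\end{align}
and $\sqrt{4\pi}\, \beta_n = \sum_j \binom nj \left( \frac hn \right)^j I_j$. For instance,
\begin{align}
 \beta_2(h) = \frac12 \left( 1 - \frac32\, h^2 + h^4 \right) \e^{h^2} \erfc(h) + \frac{2\,h - h^3}{\sqrt{4\pi}} \, .
\end{align}
Evaluating gives the following upper bounds for $\beta_2(h) + 0.14\, h$:
\begin{center}
\small
\begin{tabular}{c|ccccccccc}
$h$ & $0$ & $0.2$ & $0.4$ & $0.5$ & $0.6$ & $0.7$ & $0.8$ & $0.9$ & $1$ \\ \hline
bound & $0.5$ & $0.5195$ & $0.5272$ & $0.5285$ & $0.5290$ & $0.5291$ & $0.5289$ & $0.5289$ & $0.5290$
\end{tabular}
\end{center}
The error $\frac{\delta^2}{16}$ is $0.0025$ on the first two intervals and less than $0.0007$ on the others. This gives the first bound for $\beta_2$, and the second follows by monotonicity.

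At $h = 0$, $\frac12$, $1$ and $\frac32$, the function $\beta_4(h) + 0.1\, h$ is at most $0.5$, $0.5253$, $0.5250$ and $0.5218$, respectively. The error is $\frac{1}{128} < 0.008$, and $\beta_4(\frac32) < 0.38$. This gives both bounds for $\beta_4$.
\end{proof}

\begin{Lem} \label{l:alpha}
For all $t \geq 0$, we have
\begin{align}
 \alpha_2' \geq \tfrac47 \left( \alpha_2 - \tfrac15 \right) \, , \quad \alpha_2' \geq 0.693\, \alpha_2 - 0.264 \, , \quad \alpha_4' \geq 0.599\, \alpha_4 - 0.185 \, .
\end{align}
\end{Lem}

\begin{proof}
Since $\alpha''/\alpha'$ is nondecreasing, $\alpha'$ is a convex function of $\alpha$. It lies above its tangent lines, so for every $t_0 \geq 0$
\begin{align} \label{e:tangent}
 \alpha'(t) \geq \alpha'(t_0) + \frac{\alpha''(t_0)}{\alpha'(t_0)} \, \left( \alpha(t) - \alpha(t_0) \right) \, .
\end{align}
Set $q = \frac{n+1}{2}$. Integrating by parts in \eqref{e:alpha} gives
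\begin{align} \label{e:series}
 t\, \alpha' = (t - q)\, \alpha + 1 \quad \text{and} \quad \alpha(t) = \sum_{j=0}^{\infty} \frac{t^j}{q\, (q+1) \cdots (q+j)} \, .
\end{align}
When $n=2$, the values of $\alpha$, $\alpha'$ and $\alpha''$ at $0$ are $\frac23$, $\frac{4}{15}$ and $\frac{16}{105}$. Thus \eqref{e:tangent} with $t_0 = 0$ is the first claim.

For the other two, take $t_0 = q+1$ and set $a = \alpha(t_0)$. The differential equation in \eqref{e:series} and its derivative give $t_0\, \alpha'(t_0) = a + 1$ and $t_0\, \alpha''(t_0) = a$. Hence
\begin{align}
 \alpha' \geq \frac{a}{a+1}\; \alpha - \left( \frac{a^2}{a+1} - \frac{a+1}{q+1} \right) \, .
\end{align}
The claims follow since the series gives $2.2620 < a < 2.2621$ when $n=2$, and $1.4970 < a < 1.4971$ when $n=4$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:point}]
Write $\alpha$ for $\alpha(t)$. Suppose that $\beta_n(h) \leq b_0 - b_1\, h$ and $\alpha'(t) \geq \ell > 0$. Since $(4\pi)^{-\frac12} < 0.2821$, completing the square in $h$ bounds the left side of \eqref{e:point} by
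\begin{align}
 b_0 + p - \frac{p\, \alpha}{2} + \frac{(0.2821\, \alpha - b_1)^2}{4\, p\, \ell} \, .
\end{align}
It is therefore enough to show that
\begin{align}
 D = 4\, p\, \ell \left( c - b_0 - p + \frac{p\, \alpha}{2} \right) - (0.2821\, \alpha - b_1)^2
\end{align}
is positive. We take $(b_0,b_1)$ from Lemma \ref{l:beta} and $\ell$ from Lemma \ref{l:alpha}. By \eqref{e:series}, $\alpha_2 \geq \frac23$ and $\alpha_4 \geq \frac25$. If $n=4$ and $h \geq \frac32$, then $t \geq \frac94$ and so $\alpha_4 \geq \frac25 + \frac{4}{35}\, t > \frac35$. The following table thus covers all cases. In the last column, each coefficient has been rounded down.
\begin{center}
\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{c|c|c|c|c}
$n$ & $(b_0,b_1)$ & range of $\alpha$ & $\ell$ & lower bound for $10^5\, D$ \\ \hline
$2$ & $(0.53,\, 0.14)$ & $[\frac23 , \frac65]$ & $\frac47 (\alpha - \frac15)$ & $-1376\, \alpha^2 + 2742\, \alpha - 1192$ \\
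$2$ & $(0.39,\, 0)$ & $[\frac23 , \frac65]$ & $\frac47 (\alpha - \frac15)$ & $-1376\, \alpha^2 + 2523\, \alpha - 768$ \\
$2$ & $(0.53,\, 0.14)$ & $[\frac65 , \infty)$ & $0.693\, \alpha - 0.264$ & $25\, \alpha^2 + 200\, \alpha - 186$ \\
$2$ & $(0.39,\, 0)$ & $[\frac65 , \infty)$ & $0.693\, \alpha - 0.264$ & $25\, \alpha^2 + 1615\, \alpha - 1775$ \\
$4$ & $(0.534,\, 0.1)$ & $[\frac25 , \infty)$ & $0.599\, \alpha - 0.185$ & $140\, \alpha^2 + 399\, \alpha - 154$ \\
$4$ & $(0.38,\, 0)$ & $[\frac35 , \infty)$ & $0.599\, \alpha - 0.185$ & $140\, \alpha^2 + 4351\, \alpha - 2117$
\end{tabular}
\end{center}
In each row, $\ell$ is positive on the given range. The first two polynomials are concave and positive at both endpoints. The other four are increasing and positive at the left endpoint.
\end{proof}

\begin{Cor} \label{c:collapsed}
A cyclic collapsed shrinker $\Sigma^n \subset \RR^N$ has $F(\Sigma) > \frac{10}{7}$ if $n = 2$, and $F(\Sigma) > \frac43$ if $n = 3$ or $4$.
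\end{Cor}

\begin{proof}
When $n=3$, replace $\Sigma$ by $\Sigma \times \RR$. We can thus assume that $n$ is $2$ or $4$. Since $|\bH|^2 \leq f$, we can set $h = |\bH|$ and $t = f$ in \eqref{e:point} and integrate against $\mu_{\Sigma}$. The term multiplied by $p$ integrates to zero by Lemma \ref{l:identity}. The other two terms together integrate to at least one by Corollary \ref{c:key}. Hence $1 < c\, F(\Sigma)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
There is nothing to prove if $\lambda(M) \geq 2$. Otherwise, apply Corollary \ref{c:collapsed} to the shrinker given by Proposition \ref{p:reduce}.
\end{proof}

Although \eqref{e:key} is an equality on the round sphere, a better version of Proposition \ref{p:point} would not give the sharp constant. The obstruction is the cylinder $\Sph^1_{\sqrt2} \times \RR$, which is cyclic and collapsed. Its principal curvatures are different, so \eqref{e:amgm} is strict and the right side of \eqref{e:key} is about $1.047$. Its entropy is only about $1.033$ times that of the sphere. Consequently, bounding the right side of \eqref{e:key} by a multiple of $F$ cannot give more than $1.46$ in \eqref{e:main2}.

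\begin{thebibliography}{CIMW}

\bibitem[Al]{Al} W.K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972), 417--491.

\bibitem[Am]{Am} F. Almgren, \emph{Optimal isoperimetric inequalities}, Indiana Univ. Math. J. 35 (1986), 451--547.

\bibitem[B]{B} J. Bernstein, \emph{Li-Yau conformal volume and Colding-Minicozzi entropy of self-shrinkers}, arXiv:2407.02332.

\bibitem[BK]{BK} J. Bernstein and D. Ketover, \emph{Willmore energy and minimal fillings}, arXiv:2610.26331.

\bibitem[BW]{BW} J. Bernstein and L. Wang, \emph{A sharp lower bound for the entropy of closed hypersurfaces up to dimension six}, Invent. Math. 206 (2016), 601--627.

\bibitem[Br]{Br} S. Brendle, \emph{The logarithmic Sobolev inequality for a submanifold in Euclidean space}, Comm. Pure Appl. Math. 75 (2022), 449--454.

\bibitem[CIMW]{CIMW} T.H. Colding, T. Ilmanen, W.P. Minicozzi II and B. White, \emph{The round sphere minimizes entropy among closed self-shrinkers}, J. Differential Geom. 95 (2013), 53--69.

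\bibitem[CM1]{CM1} T.H. Colding and W.P. Minicozzi II, \emph{Generic mean curvature flow I; generic singularities}, Ann. of Math. 175 (2012), 755--833.

\bibitem[CM2]{CM2} T.H. Colding and W.P. Minicozzi II, \emph{Complexity of parabolic systems}, Publ. Math. IH\'ES 132 (2020), 83--135.

\bibitem[CM3]{CM3} T.H. Colding and W.P. Minicozzi II, \emph{Entropy and codimension bounds for generic singularities}, arXiv:1906.07609.

\bibitem[Fe]{Fe} H. Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem[Fl]{Fl} W.H. Fleming, \emph{Flat chains over a finite coefficient group}, Trans. Amer. Math. Soc. 121 (1966), 160--186.

\bibitem[HK]{HK} E. Heintze and H. Karcher, \emph{A general comparison theorem with applications to volume estimates for submanifolds}, Ann. Sci. \'Ecole Norm. Sup. 11 (1978), 451--470.

\bibitem[H]{H} G. Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990), 285--299.

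\bibitem[I]{I} T. Ilmanen, \emph{Elliptic regularization and partial regularity for motion by mean curvature}, Mem. Amer. Math. Soc. 108 (1994), no. 520.

\bibitem[KZ]{KZ} D. Ketover and X. Zhou, \emph{Entropy of closed surfaces and singular self-shrinkers}, J. Differential Geom. 110 (2018), 31--71.

\bibitem[Sa]{Sa} M. Santilli, \emph{Normal bundle and Almgren's geometric inequality for singular varieties of bounded mean curvature}, arXiv:1903.10379.

\bibitem[Wa]{Wa} S. Wang, \emph{Entropy rigidity for self-shrinking two-spheres in arbitrary codimension}, arXiv:2612.04083.

\bibitem[W1]{W1} B. White, \emph{Stratification of minimal surfaces, mean curvature flows, and harmonic maps}, J. Reine Angew. Math. 488 (1997), 1--35.

\bibitem[W2]{W2} B. White, \emph{A local regularity theorem for mean curvature flow}, Ann. of Math. 161 (2005), 1487--1519.

\bibitem[W3]{W3} B. White, \emph{Currents and flat chains associated to varifolds, with an application to mean curvature flow}, Duke Math. J. 148 (2009), 41--62.

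\bibitem[W4]{W4} B. White, \emph{Mean curvature flow with boundary}, Ars Inven. Anal. (2021), Paper No. 4.

\bibitem[Z]{Z} J.J. Zhu, \emph{On the entropy of closed hypersurfaces and singular self-shrinkers}, J. Differential Geom. 114 (2020), 551--593.

\end{thebibliography}

\end{document}
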